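\documentclass[11pt,twoside,english]{article}
\usepackage{amssymb,amsmath,babel}

\newtheorem{Theo_intro}{Theorem}
\newtheorem{Corollaire_intro}[Theo_intro]{Corollary}
\newtheorem{Lemme}{Lemma}[section]
\newtheorem{Proposition}[Lemme]{Proposition}
\newtheorem{Definition}[Lemme]{Definition}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\opi}{\overline{\pi}}
\newcommand{\eC}{e_{\mathcal C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand\CVD{{\hfill\hfil{\lower 2 pt\hbox{\vrule\vbox to 7pt
{\hrule width 6pt\vfill\hrule}\vrule}}}\vskip 0.5cm}
\def\GL{{\bf GL}}

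\title{A Liouville inequality for values of \\
Drinfeld quasi-modular forms and exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract.} {\footnotesize We call a number over $\FF_q(T)$
\emph{isolated} if it is a coordinate of an isolated solution of a system of
algebraic equations involving exponentials of Drinfeld modules and the
quasi-modular forms $E,g,h$. We prove that every finite family of isolated
numbers satisfies a Liouville inequality which is best possible, up to a
logarithmic factor, in the height and in each partial degree. The arguments of
the functions and the coefficients of the Drinfeld modules may be
transcendental, and no independence hypothesis is needed. As a special case we
obtain the Drinfeldian analogue of Nesterenko's measure for the values of
Ramanujan's functions.}

\section{Introduction}\label{intro}

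In \cite{BP}, Bosser and Pellarin introduced Drinfeld quasi-modular forms and
studied their hyperderivatives. Their motive was to carry over to positive
characteristic Nesterenko's theory of the values of Eisenstein series. That
theory deals with two questions about a polynomial in these values: whether it
vanishes, and how small it can be when it does not.

This article is about the second question. We answer it, up to a logarithmic
factor, for all the numbers which can be defined by finitely many equations in
Drinfeld quasi-modular forms and exponentials.

\medskip

\noindent {\bf The classical framework.}
Nesterenko proved in \cite{Nes} that $e^{2\pi{\rm i}z}$, $E_2(z)$, $E_4(z)$,
$E_6(z)$ always generate a field of transcendence degree at least $3$ over
$\QQ$. When this degree is $3$, he gave in \cite{Nes2} a measure of algebraic
independence for a transcendence basis $\alpha$. If $P\neq0$ has integer
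coefficients, degree $\le D$ and logarithmic height $\le H$, it yields
\begin{equation}\label{classical}
\log|P(\alpha)|\ge -c\,(H+D)\,D^3\,\bigl(\log(H+D+1)\bigr)^{c}.
\end{equation}
The box principle shows that only the last factor can be improved.

Such estimates are known for very few numbers. For the exponential function at
arbitrary points, they belong with the conjectural quantitative refinements of
Schanuel's conjecture (see \cite[Section 4]{Wa}). Inequalities of Liouville's
kind, valid for every polynomial which does not vanish at the point, have
recently been proved for the values of $E$-functions and of Mahler functions
\cite{FR,AF1,AF2}. They concern values at algebraic points.

\medskip

\noindent {\bf Drinfeldian framework.}
We keep the notation of \cite{BP}. Thus $A=\FF_q[T]$, $K=\FF_q(T)$,
$K_\infty=\FF_q((1/T))$, the field $C$ is the completed algebraic closure of
$K_\infty$, with $|T|=q$, and $\Omega=C\setminus K_\infty$. We write $\eC$ for
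the Carlitz exponential, $\opi$ for its fundamental period, and
$t(z)=1/\eC(\opi z)$. The functions $E,g,h$ of Gekeler \cite{Ge} generate the
ring of quasi-modular forms \cite[Theorem 1]{BP}. The algebraic closures of $K$
and $K_\infty$ in $C$ are $\overline K$ and $\overline K_\infty$. For
$\ba=(a_1,\ldots,a_r)\in C^r$ with $a_r\neq0$, we denote by $\exp(\ba;x)$ the
exponential of the Drinfeld module $T\mapsto T+a_1\tau+\cdots+a_r\tau^r$.

By an \emph{elementary system} over a subfield $L$ of $C$ we mean a finite
system of equations in unknowns $x_1,\ldots,x_m\in C$, each of which is either
a polynomial equation with coefficients in $L$, or has one of the forms
$$x_i=\exp(x_{j_1},\ldots,x_{j_r};x_j),\qquad x_i=E(x_j),\qquad
x_i=g(x_j),\qquad x_i=h(x_j).$$
It is understood that $x_{j_r}\neq0$ in the first case and that $x_j\in\Omega$
in the others. An element of $C$ is \emph{isolated} if it is a coordinate of an
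isolated solution of an elementary system over $K$. The notion is modelled on
that of an exponentially algebraic number (see \cite{Ki}).

For example, $\opi$, $\eC(\opi^2)$, $\eC(\eC(1))$, the fixed points of $\eC$ and
the zeros of $E$ are isolated. So are $z,t(z),E(z),g(z),h(z)$, as soon as one
of them is. Our main result is the following.

\begin{Theo_intro}\label{theo1}
Let $\alpha_1,\ldots,\alpha_l$ be isolated numbers. There exists $c>0$ such that,
for every $P\in A[X_1,\ldots,X_l]$, either $P(\alpha_1,\ldots,\alpha_l)=0$, or
$$\log|P(\alpha_1,\ldots,\alpha_l)|\ge-c\,\cN\bigl(\log(\cN+2)\bigr)^{c},$$
where $\cN=(1+\deg_TP)(1+\deg_{X_1}P)\cdots(1+\deg_{X_l}P)$.
\end{Theo_intro}

The factor $\cN$ cannot be improved. Indeed, we will see that the $\alpha_i$ lie
in a local field. So if they are algebraically independent over $K$, the box
principle gives, for any prescribed bounds $d_0,\ldots,d_l$, a polynomial
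$P\neq0$ with partial degrees $<d_i$ such that
$\log|P(\alpha)|\le-c'd_0\cdots d_l+c''(d_0+\cdots+d_l)$, where $c'>0$.
In particular, every transcendental isolated number has transcendence type at
most $2+\varepsilon$ for all $\varepsilon>0$, and $2$ is the least possible
value.

To prove Theorem \ref{theo1}, we define in Section \ref{basic} a subfield $\EE$
of $\overline K_\infty$ containing $K$, by a condition of descent under the
Frobenius map. Our first task is to show that $\EE$ is large. Let $s$ be a new
variable, let $\TT$ be the ring of series in $C[[s]]$ which converge for
$|s|\le1$, and put $(\sum c_is^i)^{(k)}=\sum c_i^{q^k}s^i$.

\begin{Theo_intro}\label{theo2}
The field $\EE$ is algebraically closed and has the following properties.
\begin{itemize}
\item[\emph{(i)}] The isolated solutions of an elementary system over $\EE$
have their coordinates in $\EE$.
\item[\emph{(ii)}] Let $\Phi\in\Mat_n(\EE[s])$ be such that $\det\Phi$ vanishes at
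most at $s=T$. If $\psi\in\TT^n$ satisfies $\psi^{(-1)}=\Phi\psi$, then $\psi$
is entire and $\psi(T)\in\EE^n$.
\item[\emph{(iii)}] If $\alpha\in\EE$ is separable over $K_\infty$, all its
hyperderivatives with respect to $T$ belong to $\EE$.
\end{itemize}
\end{Theo_intro}

The equations in (ii) are those of Anderson, Brownawell and Papanikolas
\cite{ABP}. Hence $\EE$ also contains the periods of all rigid analytically
trivial dual $t$-motives defined over $\overline K$, or over $\EE$ itself.

Our second task is to prove the inequality, in the following more precise form.

\begin{Theo_intro}\label{theo3}
Let $\alpha_1,\ldots,\alpha_l\in\EE$. There exists $c>0$ with the following
property. Let $d_1,\ldots,d_l$ be positive integers, let $W$ be the
$\FF_q$-vector space spanned by the numbers
$\alpha_1^{\nu_1}\cdots\alpha_l^{\nu_l}$ with $0\le\nu_i<d_i$, and let
$\cN=\dim W$. Then every non-zero $x\in W$ satisfies
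$$\log|x|\ge-c\,\cN\bigl(\log(\cN+2)\bigr)^{c}.$$
\end{Theo_intro}

Theorem \ref{theo1} follows from Theorem \ref{theo2} (i) and from Theorem
\ref{theo3} applied to $T,\alpha_1,\ldots,\alpha_l$. In Section \ref{appli} we
deduce two Corollaries. Heights of algebraic elements are absolute and
logarithmic, and $T$ has height $1$.

\begin{Corollaire_intro}\label{coro1}
Let $\alpha\in\EE^l$, and let $\kappa$ be the transcendence degree of
$K(\alpha)$ over $K$. There exists $c>0$ such that the following holds for all
integers $D,H\ge1$.
\begin{itemize}
\item[\emph{(i)}] If $P\in A[X_1,\ldots,X_l]$ has degree $\le D$ in the $X_i$ and
degree $\le H$ in $T$, and if $P(\alpha)\neq0$, then
$$\log|P(\alpha)|\ge-c\,(H+D)\,D^{\kappa}\bigl(\log(H+D+1)\bigr)^c.$$
\item[\emph{(ii)}] If $\kappa\ge1$, and if $\beta_1,\ldots,\beta_l\in\overline K$
have height $\le H$ and generate an extension of $K$ of degree $\le D$, then
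$$\log\max_i|\alpha_i-\beta_i|\ge-c\,H\,D^{1+1/\kappa}\bigl(\log(H+D+1)\bigr)^c.$$
\end{itemize}
\end{Corollaire_intro}

\begin{Corollaire_intro}\label{coro2}
Let $z\in\Omega$. Either the five numbers $z,t(z),E(z),g(z),h(z)$ are
algebraically independent over $\EE$, or they all belong to $\EE$.

In particular, if the coordinates of $\alpha=(t(z),E(z),g(z),h(z))$ are
algebraically dependent over $K$, then inequality (\ref{classical}) holds, with
$c$ depending on $z$, for all $P$ as in Corollary \ref{coro1} (i).
\end{Corollaire_intro}

\noindent \emph{Remarks about earlier work and about the method.}
For $t$-motives defined over $\overline K$, the algebraic relations among periods
are described by the theory of \cite{ABP,Pa}; see also \cite{CP,MN}. Lower bounds
for linear forms in Drinfeld logarithms of algebraic points were given by Bosser
\cite{Bos}. Denis \cite{De} applied Mahler's method to Carlitz logarithms, and
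the measures provided by that method are discussed in \cite[Section 4.2]{Pel2}.
These works start from algebraic data. We know of no earlier measure which
applies to iterated values of the functions, or to solutions of general
implicit equations.

Our proof uses no elimination theory, no multiplicity estimate and no Galois
group. Its main step is a gap principle (Proposition \ref{gap}): if one
polynomial in the $\alpha_i$ has a large finite valuation $M$, then polynomials
of slightly larger degree take valuations of every order of magnitude below $M$.
Their products have nearly $M$ distinct valuations, and so $M$ cannot be much
larger than $\cN$.

Three ingredients come from elsewhere. The logarithmic bound
(\ref{logdegree}) for degrees in $s$ was found by Pellarin \cite{Pel} for his
deformations of quasi-modular forms, and he used it together with Frobenius
twists to prove multiplicity estimates. Lemma \ref{twist} (i) is an argument of
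the same kind, also familiar from Stepanov's method \cite{Bom}. Lemma
\ref{cartier} rests on the decomposition into $q$-th powers used in Christol's
theorem \cite{Ch}. Finally, the fields $L_k$ below play a part similar to that of
the kernels of hyperderivatives in \cite[Section 5]{BP} and \cite{MP}.

We also point out what is not proved here. Our inequalities hold whatever
$\kappa$ is, and we do not compute $\kappa$; so the conjecture on transcendence
degrees stated in \cite{BP} is not treated. We do not make the constants
explicit. Because of the logarithmic factor, we do not exclude that an element
of $\EE$ has infinite irrationality exponent.

\section{Basic properties of admissible fields.\label{basic}}

In this Section we define the field $\EE$ and establish its formal properties.

\begin{Definition}
A \emph{Frobenius system} is a pair $(\Phi,\psi)$, with
$\Phi\in\Mat_n(\overline K_\infty[s])$ and $\psi\in\TT^n$ for some $n\ge1$,
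such that
$$\psi=\Phi\psi^{(1)},\qquad\det\Phi^{(k)}(T)\neq0\quad\text{for all }k\ge0.$$
\end{Definition}

The next Lemma is a variant of \cite[Proposition 3.1.3]{ABP}.

\begin{Lemme}\label{decay}
Let $(\Phi,\psi)$ be a Frobenius system and write $\psi=\sum_i\bp_is^i$. There
exists $\rho>1$ such that $\log|\bp_i|\le-\rho^i$ for all large $i$; in
particular $\psi$ is entire. The entries of all the $\bp_i$ lie in one finite
extension of $K_\infty$.
\end{Lemme}

\noindent\emph{Proof.} Write $\Phi=\sum_{j=0}^d\Phi_js^j$ with $d\ge1$, so that
\begin{equation}\label{recursion}
\bp_i=\Phi_0\bp_i^{(1)}+{\mathbf b}_i,\qquad
{\mathbf b}_i=\sum_{j=1}^d\Phi_j\bp_{i-j}^{(1)},
\end{equation}
where $\bp_i=0$ for $i<0$. Choose $\gamma\ge0$ with $\log|\Phi_j|\le\gamma$ for
all $j$, and put $m_i=\inf_{j\ge i}(-\log|\bp_j|)$. Then
$m_{i+d}\ge qm_i-\gamma$, whence $m_{i+d}-\gamma\ge q(m_i-\gamma)$. Since
$m_i$ tends to infinity, the first assertion follows.

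As an equation for $\bp_i$, (\ref{recursion}) has the identity as Jacobian
matrix. By induction, all the $\bp_i$ are therefore algebraic over $K_\infty$.
For large $i$, the vector $\bp_i$ is so small that it is the limit of the
iterates of $0$ under $Y\mapsto\Phi_0Y^{(1)}+{\mathbf b}_i$. It then lies in the
complete field generated over $K_\infty$ by the entries of the $\Phi_j$ and of
$\bp_0,\ldots,\bp_{i-1}$.\CVD

Given a Frobenius system, we put
$$y_k=\bigl(T,\psi^{(k)}(T)\bigr)\in\overline K_\infty^{\,n+1}\qquad(k\ge0).$$
For $0\le j\le k$ we have
\begin{equation}\label{iterate}
\psi^{(j)}(T)=\Phi^{(j)}(T)\cdots\Phi^{(k-1)}(T)\,\psi^{(k)}(T).
\end{equation}
We say that the system is \emph{defined over} a field $L\supset K$ if $L$
contains the coefficients of $\Phi$ and the entries of $\psi(T)$. In this case
we set
$$L_k=L^{q^k}(y_k).$$
The matrix $\Phi^{(k)}(T)$ is invertible and has its entries in $L_k$. Hence
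$L=L_0\supset L_1\supset L_2\supset\cdots$.

\begin{Definition}
A finitely generated extension $L\subset\overline K_\infty$ of $K$ is
\emph{admissible} if there exist a Frobenius system defined over $L$ and an
integer $b\ge0$ such that $L^{q^b}\subset L_k$ for all $k$. It is
\emph{strictly admissible} if one can take $b=0$. We denote by $\EE$ the union
of the admissible fields.
\end{Definition}

\begin{Lemme}\label{formal}
The set $\EE$ is an algebraically closed field containing $K$, and every finite
subset of $\EE$ lies in an admissible field. If $(\Phi',\psi')$ is a Frobenius
system and $\Phi'$ has its coefficients in $\EE$, then the entries of all the
vectors $\psi'^{(k)}(T)$ belong to $\EE$.
\end{Lemme}

\noindent\emph{Proof.} The field $K$ is admissible, with $\Phi=\psi=1$. The
compositum of two admissible fields is admissible, for the direct sum of the two
systems.

Let $L$ be admissible, with $b$ as in the definition, and let $L'=L(\alpha)$ with
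$\alpha$ algebraic over $L$. Choose $a$ such that $\beta=\alpha^{q^a}$ is
separable over $L$. Then $L'^{q^a}\subset L(\beta)=L(\beta^{q^k})$ for all $k$.
Thus $L'^{q^{a+b}}\subset L'_k$, and $L'$ is admissible for the same system.

Suppose now that the coefficients of $\Phi'$ lie in $L$, and put
$L'=L(\psi'(T))$. By (\ref{iterate}), $L'=L(\psi'^{(k)}(T))$ for all $k$. For the
direct sum of the two systems we get
$L'^{q^b}\subset L^{q^b}(\psi'^{(k)}(T))\subset L'_k$.\CVD

\begin{Lemme}\label{strict}
If $L$ is admissible, then $L^{q^b}$ is contained in a strictly admissible field
for some $b$.
\end{Lemme}

\noindent\emph{Proof.} The decreasing fields $L_k$ contain $L^{q^b}$, over which
$L$ is finite. Increasing $b$, we may thus suppose that $L_k=L_b$ for $k\ge b$.
The system $(\Phi^{(b)},\psi^{(b)})$ is defined over $L'=L_b$. For this system,
$$L'_k=L'^{q^k}(y_{b+k})\supset L^{q^{b+k}}(y_{b+k})=L_{b+k}=L'.$$
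Hence $L'$ is strictly admissible.\CVD

\section{Isolated solutions and admissible fields.\label{isolated}}

We now prove Theorem \ref{theo2}. In Section \ref{background} we attach a
Frobenius system to any value of a Drinfeld exponential, and we express $E,g,h$
by means of exponentials and quasi-periodic functions. The link between
isolation and admissibility is made in Section \ref{link}.

\subsection{Background on Anderson generating functions.\label{background}}

We have $\exp(\ba;x)=\sum_{i\ge0}e_i(\ba)x^{q^i}$, where the polynomials
$e_i\in K[\ba]$ are given by $e_i=0$ for $i<0$, $e_0=1$ and
\begin{equation}\label{exprec}
(T^{q^i}-T)\,e_i=\sum_{j=1}^ra_je_{i-j}^{q^j}.
\end{equation}
It follows that $|e_i(\ba)|^{1/q^i}$ tends to $0$, uniformly for bounded $\ba$.
Following Anderson \cite{An} (see also \cite[Section 2]{Pel}), put
$$f=f(\ba;x;s)=\sum_{i\ge0}\frac{e_i(\ba)x^{q^i}}{T^{q^i}-s}\in\TT.$$
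We write $\eta_0(\ba;x)=\exp(\ba;x)$, and $\eta_j(\ba;x)=f^{(j)}(T)$ for
$1\le j\le r$. These are entire functions of $(\ba,x)$, with Taylor coefficients
in $K$. From (\ref{exprec}) we get the first of the following identities, and the
second is its value at $s=T$:
\begin{equation}\label{agf}
\sum_{j=1}^ra_jf^{(j)}=(s-T)f+\eta_0,\qquad
x=\eta_0-\sum_{j=1}^ra_j\eta_j.
\end{equation}

Let $\Theta=(-T)^{-q/(q-1)}\prod_{i\ge1}(1-s/T^{q^i})$ be the function denoted by
$\Omega$ in \cite{ABP}. It satisfies $\Theta=(s-T^q)\Theta^{(1)}$ and, for a
suitable choice of the root, $\Theta(T)=-1/\opi$. By Lemma \ref{formal},
$\opi\in\EE$. Consider the vector
\begin{equation}\label{vector}
\psi=(\psi_0,\ldots,\psi_r)=\Theta\cdot(1,f^{(1)},\ldots,f^{(r)}).
\end{equation}
Twisting the first identity of (\ref{agf}), we find
\begin{equation}\label{system}
\left\{\begin{array}{ccl}
\psi_0&=&(s-T^q)\psi_0^{(1)}\\
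\psi_1&=&a_1^q\psi_1^{(1)}+\cdots+a_r^q\psi_r^{(1)}-\eta_0^q\psi_0^{(1)}\\
\psi_j&=&(s-T^q)\psi_{j-1}^{(1)}\qquad(2\le j\le r).
\end{array}\right.
\end{equation}
The matrix $\Phi$ of this system has determinant $\pm a_r^q(s-T^q)^r$. Thus
$(\Phi,\psi)$ is a Frobenius system when $\ba$ and $x$ are algebraic over
$K_\infty$ and $a_r\ne0$.

For $z\in\Omega$, put $\ba(z)=(g(z),-h(z)^{q-1})$. By \cite{Ge}, the kernel of
$\exp(\ba(z);\cdot)$ is the lattice $\opi(Az+A)$. We also need Gekeler's
expression of $E$ as a quasi-period (\cite[Section 7]{Ge2}; it is the identity
$\boldsymbol E(z,\theta)=E(z)$ of \cite[Section 3]{Pel}):
\begin{equation}\label{quasi}
\opi E(z)=h(z)\,\eta_1(\ba(z);\opi).
\end{equation}

\begin{Lemme}\label{graph}
In a neighbourhood of each of its points, the graph of $(E,g,h)$ is the set of
$(z,Y_1,Y_2,Y_3)$ such that, with $\ba=(Y_2,-Y_3^{q-1})$,
$$\eta_0(\ba;\opi)=\eta_0(\ba;\opi z)=0,\qquad\opi Y_1=Y_3\,\eta_1(\ba;\opi).$$
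\end{Lemme}

\noindent\emph{Proof.} The graph satisfies these equations. Conversely, take a
solution close to the point of the graph above $z_0$. The kernel $\Lambda$ of
$\exp(\ba;\cdot)$ is a lattice of rank $2$ which contains $\Lambda'=\opi(Az+A)$.
Fix a closed disc about $0$ containing $\opi$ and $\opi z_0$. It contains two
independent elements of $\Lambda$, hence a basis of successive minima of
$\Lambda$. By the theory of Newton polygons, the number of zeros of
$\exp(\ba;\cdot)$ in the disc is a locally constant function of $\ba$. As $\ba$
and $\ba(z)$ are both close to $\ba(z_0)$, the lattices $\Lambda$ and $\Lambda'$
have the same points in the disc. Hence $\Lambda=\Lambda'$ and $\ba=\ba(z)$. Then
$Y_3/h(z)$ lies in $\FF_q^\times$ and is close to $1$, so $Y_3=h(z)$. Finally
$Y_1=E(z)$ by (\ref{quasi}).\CVD

\subsection{Admissibility of isolated solutions.\label{link}}

\begin{Proposition}\label{propiso}
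Consider a finite system made of polynomial equations over $\EE$ and of blocks
of equations
\begin{equation}\label{block}
w_j=\eta_j(a_1,\ldots,a_r;x)\qquad(0\le j\le r),
\end{equation}
where $a_1,\ldots,a_r,x,w_0,\ldots,w_r$ are among the unknowns and $a_r\neq0$.
Then every isolated solution $\bx\in C^m$ belongs to $\EE^m$.
\end{Proposition}

\noindent\emph{Proof.} Let $L'$ be an admissible field containing $\opi$ and the
coefficients of the polynomial equations.

We first check that $\bx$ is algebraic over $K_\infty$. Let ${\mathcal T}$ be the
Tate algebra, over the local field $K_\infty L'$, of a polydisc about $0$ which
contains $\bx$. The elements of ${\mathcal T}$ vanishing at $\bx$ form a prime
ideal ${\mathcal P}$, which contains all the equations. If ${\mathcal P}$ were not
maximal, it would define an affinoid space of pure positive dimension. This
property is preserved by extension of the scalars to $C$ (see \cite{Co}), and
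$\bx$ would not be isolated. So ${\mathcal P}$ is maximal, and
${\mathcal T}/{\mathcal P}$ is finite over $K_\infty$.

Since $\bx$ is isolated, the quotient of $C[[{\mathbf X}-\bx]]$ by the ideal of the
equations has finite dimension, say $\mu$. Put $L=L'(\bx)$. We endow $L$ with the
direct sum of the Frobenius system of $L'$ and of the systems (\ref{system})
attached to the blocks. This sum is defined over $L$. We claim that
\begin{equation}\label{index}
[L:L'L_k]\le\mu\qquad\text{for all }k.
\end{equation}

Fix $k$ and let $B=C\otimes_{L'L_k}L$. This is a $C$-algebra of dimension
$[L:L'L_k]$. For $\gamma\in L$, we write $\widetilde\gamma=1\otimes\gamma$ and we
identify $\gamma$ with $\gamma\otimes1$. Thus $\widetilde\gamma=\gamma$ when
$\gamma\in L'L_k$. As $L^{q^k}\subset L_k$, the algebra $B$ is local, and every
element of its maximal ideal ${\mathfrak m}$ has $q^k$-th power zero. Entire
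functions can be evaluated on $B$ by Taylor's formula. We show that
$\widetilde\bx\in B^m$ is a solution of our system.

This is clear for the polynomial equations. Consider a block (\ref{block}). As
$\partial\eta_0/\partial x=1$, there exists $x^*\in B$ such that
$x^*\equiv x\pmod{\mathfrak m}$ and
$\eta_0(\widetilde\ba;x^*)=\widetilde w_0$. Let $\psi$ and $\psi^*$ be the
vectors (\ref{vector}) formed with $(\ba;x)$ and with $(\widetilde\ba;x^*)$. They
are congruent modulo ${\mathfrak m}$, so $\psi^{*(k)}=\psi^{(k)}$. By
(\ref{system}), and because $\widetilde T=T$, we have
$\psi^*=\widetilde\Phi\psi^{*(1)}$. The entries of $\psi^{(k)}(T)$ lie in $L_k$,
and therefore
$$\psi^*(T)=\widetilde\Phi(T)\cdots\widetilde\Phi^{(k-1)}(T)\,\psi^{(k)}(T)
=\widetilde{\psi(T)}.$$
Dividing by $\Theta(T)\in L'$, we get
$\eta_j(\widetilde\ba;x^*)=\widetilde w_j$ for $1\le j\le r$. The second identity
of (\ref{agf}) now gives
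$x^*=\widetilde w_0-\sum_{j\ge1}\widetilde a_j\widetilde w_j=\widetilde x$. So
$\widetilde\bx$ satisfies (\ref{block}).

Since $\widetilde\bx$ generates the $C$-algebra $B$, we obtain $\dim B\le\mu$,
which is (\ref{index}). The extension in (\ref{index}) is purely inseparable, so
$L^{q^\mu}\subset L'L_k$. If $b$ is such that $L'^{q^b}\subset L'_k$ for all $k$,
we conclude that $L^{q^{\mu+b}}\subset L_k$ for all $k$. Thus $L$ is
admissible.\CVD

\subsection{Proof of Theorem \ref{theo2}.}

By Lemma \ref{formal}, the field $\EE$ is algebraically closed. Part (ii) follows
from Lemmata \ref{decay} and \ref{formal}, since $(\Phi^{(1)},\psi)$ is a
Frobenius system.

For Part (i), we replace the equations involving $E,g,h$ by those of Lemma
\ref{graph}, and we introduce new unknowns so that the functions $\eta_j$ occur
only in complete blocks (\ref{block}). Near the given solution, the new unknowns
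are continuous functions of the old ones. The solution thus remains isolated, and
Proposition \ref{propiso} applies.

For Part (iii), let $\partial_j$ be the $j$-th hyperderivative with respect to $T$
on the separable closure of $K_\infty$. It is continuous on each finite separable
extension. Let $L$ be an admissible field containing $\alpha$, with system
$(\Phi,\psi)$ and exponent $b$, and put $J=jq^b$. For every $k$ we have
$\alpha^{q^b}\in L_k=L^{q^k}[y_k]$. By Lemma \ref{decay}, if $k$ is large, the
elements of $L^{q^k}$ and the coefficients of $\psi^{(k)}$ are separable over
$K_\infty$ and are killed by $\partial_1,\ldots,\partial_J$. Then
$$\partial_i\bigl(\psi^{(k)}(T)\bigr)=(\partial_{s,i}\psi)^{(k)}(T)
\qquad(0\le i\le J),$$
where $\partial_{s,i}$ is the hyperderivative with respect to $s$. By Leibniz's
rule, the vector $(\partial_{s,i}\psi)_{i\le J}$ belongs to a block triangular
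Frobenius system, whose matrix has coefficients in $L$ and diagonal blocks
$\Phi$. So the numbers above lie in $\EE$, by Lemma \ref{formal}. Hence
$(\partial_j\alpha)^{q^b}=\partial_J(\alpha^{q^b})\in\EE$, and
$\partial_j\alpha\in\EE$.\CVD

\section{Proof of Theorem \ref{theo3}.\label{main}}

Let $L$ be a strictly admissible field, with system $(\Phi,\psi)$ of size $n$.
Let $\KK$ be a finite extension of $K_\infty$ containing $L$ and the coefficients
of $\psi$.

We make two normalisations, both of which preserve the equalities $L_k=L$. If
$\KK$ has constant field $\FF_{q^a}$, we replace $L$ by $L\FF_{q^a}$, the matrix
$\Phi$ by $\Phi\Phi^{(1)}\cdots\Phi^{(a-1)}$, and $q$ by $q^a$. So we may suppose
that $\KK=\FF_q((u))$, and we denote by $v$ the $u$-adic valuation. Next,
replacing $(\Phi,\psi)$ by $(T^{i(q-1)}\Phi,T^{-i}\psi)$ with $i$ large, we may
suppose that the coefficients of $\psi$ lie in $\FF_q[[u]]$.

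Let $\xi_1,\ldots,\xi_r\in\FF_q[[u]]$ generate the field $L$ over $\FF_q$, and put
$R=\FF_q[\xi_1,\ldots,\xi_r]$. Let $d_1,\ldots,d_r$ be positive integers. For a
real number $H\ge0$, we define
$$R_H=\sum_{0\le\nu_i\le Hd_i}\FF_q\,\xi_1^{\nu_1}\cdots\xi_r^{\nu_r},\qquad
V_H=\{v(x):x\in R_H,\ x\neq0\}.$$
Then $R_HR_{H'}\subset R_{H+H'}$. Since the residue field of $\KK$ is $\FF_q$, the
set $V_H$ has exactly $\dim R_H$ elements.

\emph{The constants $c_1,c_2,\ldots$, and those implied by the symbol $O$, depend
only on $(\Phi,\psi)$, $\KK$ and the $\xi_i$. They do not depend on
$d_1,\ldots,d_r$.} Note that any fixed element of $R$ lies in $R_{O(1)}$.

\medskip

\noindent \emph{Plan of Section \ref{main}.}
The Theorem will follow quickly, in Section \ref{end}, from the next statement.

\begin{Proposition}\label{gap}
There exists $c_0$ with the following property. Let $M\in V_1$ with $M\ge c_0$,
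and put $\Lambda=(\log M)^{c_0}$. Then, for every real number $m$ with
$1\le m\le M/\Lambda$, the set $V_\Lambda$ meets the interval $(m,\Lambda m]$.
\end{Proposition}

Here is the idea of its proof. Suppose that there is a long gap in the valuations
after $m$, and that the number of elements of $V_H$ below the gap grows like $H^j$
in some range of $H$. A dimension count then shows that any $j+1$ coordinates of
$(s,\psi)$ satisfy an approximate algebraic relation (Section \ref{relations}).
Because $L$ is strictly admissible, every element of $R$ is, up to a denominator,
the value at $s=T$ of a twisted polynomial in $(s,\psi)$. So the relations bound
the number of valuations up to a point far beyond the gap, and the bound still
grows like $H^j$. But the powers of an element at the upper end of the gap already
account for one factor $H$. The exponent $j$ must therefore drop by one when $H$
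increases (Section \ref{drop}), and this cannot happen indefinitely.

\subsection{Preliminaries.\label{prelim}}

Let $\cA(H,N)$ be the $\FF_q$-vector space of polynomials in $X_0,\ldots,X_n$ of
total degree $\le N$ with coefficients in $R_H$. For $F\in R[X_0,\ldots,X_n]$, we
expand
$$F(s,\psi)=\sum_{i\ge0}\gamma_i(s)u^i,\qquad\gamma_i\in\FF_q[s],$$
and we denote by $\ord F\in[0,\infty]$ the order of this series in $u$. By Lemma
\ref{decay}, the coefficient of $u^i$ in an entry of $\psi$ has degree
$O(\log(i+2))$ in $s$. Hence, if $F$ has total degree $\le N$ with $N\geq1$,
\begin{equation}\label{logdegree}
\deg\gamma_i=O\bigl(N\log(i+2)\bigr).
\end{equation}
For $k\ge0$, we define an $\FF_q$-algebra homomorphism $\sigma_k$ by
\begin{equation}\label{sigma}
\sigma_kF=F(s,\psi)^{(k)}\big|_{s=T}=\sum_{i\ge0}\gamma_i(T)u^{iq^k}.
\end{equation}
Equivalently, we raise the coefficients of $F$ to the power $q^k$ and we evaluate
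at $y_k$. In particular $\sigma_kF\in L$. We need three Lemmata about these maps.

\begin{Lemme}\label{twist}
There exists $c_1$ such that the following holds for every $F$ of total degree
$\le N$, where $N\ge1$, with $w=\ord F$.
\begin{itemize}
\item[\emph{(i)}] If $q^k\ge c_1N\log(w+2)$, then $v(\sigma_kF)\le q^kw$.
\item[\emph{(ii)}] If $q^k\sqrt w\ge c_1N$, then $v(\sigma_kF)\ge q^kw/2$.
\end{itemize}
\end{Lemme}

\noindent\emph{Proof.} We may suppose that $w$ is finite. By (\ref{logdegree}),
there is a constant $c$ such that the term of index $i$ in (\ref{sigma}) has
valuation at least $iq^k-cN\log(i+2)$. Take $c_1=4c$.

In case (i), we use $\log(i+2)\le2(i-w)\log(w+2)$ for $i>w$. It shows that the
terms of index $i>w$ have valuation $>wq^k$. The term of index $w$ has valuation
$\le wq^k$, because $\gamma_w(T)$ is a non-zero polynomial in $T$.

In case (ii), we have $w\ge1$, and we use $\log(i+2)\le2\sqrt i$ for $i\ge w$. It
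shows that the term of index $i$ has valuation $\ge iq^k/2$.\CVD

We fix a non-zero $\delta\in R$ such that $\delta T$, the entries of
$\delta\psi(T)$ and the coefficients of $\delta\Phi$ lie in $R$. Since
$L=L_1=L^q[y_1]$, we can also require that
\begin{equation}\label{generate}
\delta^q\xi^\nu\in R^q[y_1]\qquad\text{for all }\nu\in\{0,\ldots,q-1\}^r.
\end{equation}
Here and below, for a subset $S$ of $L$, the notation $S^q$ stands for the set of
$q$-th powers of its elements.

\begin{Lemme}\label{denominator}
There exists $c_2$ such that, for every $k\ge1$, there is a non-zero
$\delta_k\in R$ with $v(\delta_k)\le c_2q^k$ and
$$\delta_k^N\,\sigma_k\bigl(\cA(H,N)\bigr)\subset R_{q^k(H+c_2N)}$$
for all $H\ge0$ and all integers $N\ge0$.
\end{Lemme}

\noindent\emph{Proof.} Let $d$ be the degree of $\Phi$ in $s$. The matrix
$B_i=\delta^{d+q^i}\Phi^{(i)}(T)$ has its entries in $R_{O(q^i)}$. Its
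determinant is non-zero, and equals $\delta^{nd}\sigma_i(F)$, where $F$ is the
fixed polynomial $\det(\delta\Phi(X_0))$. Lemma \ref{twist} (i) applies to $F$ for
all large $i$, so $v(\det B_i)=O(q^i)$.

Put $\delta_k=\delta\prod_{i<k}\det B_i$. Then $v(\delta_k)=O(q^k)$. By
(\ref{iterate}) with $j=0$ and Cramer's rule, $\delta_k$ and the entries of
$\delta_ky_k$ lie in $R_{O(q^k)}$. Since $(R_H)^{q^k}\subset R_{q^kH}$, the
Lemma follows.\CVD

The next Lemma goes in the opposite direction. It is the only place where strict
admissibility is used, through (\ref{generate}).

\begin{Lemme}\label{cartier}
There exists an integer $c_3$ such that, for every $k\ge1$, there is a non-zero
$\varepsilon_k\in R$ with $v(\varepsilon_k)\le c_3q^{2k}$ and
$$\varepsilon_kR_{q^kH}\subset\sigma_k\bigl(\cA(H+c_3q^k,\,c_3kq^k)\bigr)
\qquad\text{for all }H\ge0.$$
\end{Lemme}

\noindent\emph{Proof.} By (\ref{iterate}) with $j=1$, the entries of
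$\delta^{q^k}y_1$ are polynomials in $y_k$ of degree $O(k)$, with coefficients in
$(R_{O(q^k)})^q$. We substitute these expressions in (\ref{generate}). We obtain
a constant $c$ and a power $\varepsilon$ of $\delta$, of exponent $O(q^k)$, such
that
$$\varepsilon\,\xi^\nu\in\sum_{|\mu|\le ck}(R_{cq^k})^q\,y_k^\mu
\qquad\text{for all }\nu\in\{0,\ldots,q-1\}^r.$$
Each of the monomials spanning $R_H$ is the product of such a $\xi^\nu$ by the
$q$-th power of an element of $R_{H/q}$. Thus, for all $H\ge0$,
\begin{equation}\label{onestep}
\varepsilon R_H\subset\sum_{|\mu|\le ck}(R_{H/q+cq^k})^q\,y_k^\mu.
\end{equation}
Put $n_i=1+q+\cdots+q^{i-1}$. By induction on $i\ge1$ we get
$$\varepsilon^{n_i}R_H\subset
\sum_{|\mu|\le ckn_i}(R_{H/q^i+2cq^k})^{q^i}\,y_k^\mu.$$
Indeed, to pass from $i$ to $i+1$, we multiply by $\varepsilon^{q^i}$ and we apply
(\ref{onestep}) inside each $q^i$-th power. The Lemma is the case $i=k$, with
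$\varepsilon_k=\varepsilon^{n_k}$ and with $q^kH$ in place of $H$.\CVD

\subsection{Approximate relations.\label{relations}}

We begin the proof of Proposition \ref{gap}. Put $\lambda=\log M$. Let $Q=q^k$ be
the smallest power of $q$ such that $Q\ge\lambda^{4n+5}$, and set
$$N=\lfloor Q/\lambda^2\rfloor,\qquad Q'=Q^{4n+7}=q^{k'},\qquad N'=c_3k'Q'.$$
By taking $c_0$ large, we may suppose that $\lambda$ exceeds any given constant,
and that
\begin{equation}\label{room}
Q\,Q'^{(n+2)(n+3)}\le\Lambda.
\end{equation}
The inequalities below are meant for $\lambda$ large enough.

For $H\ge1$, let $\varphi(H)$ be the number of elements of $V_H$ which are
$\le m$, and let $m^+(H)$ be the smallest element of $V_H$ which is $>m$. The
function $\varphi$ is positive and non-decreasing. The function $m^+$ is
non-increasing, and $m^+(H)\le M$. The space
$$\overline R_H=R_H/\{x\in R_H:v(x)>m\}$$
has dimension $\varphi(H)$. We choose a subspace $U_H$ of $R_H$ which maps
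isomorphically onto it. The non-zero elements of $U_H$ have valuation $\le m$.

We suppose, by contradiction, that
\begin{equation}\label{absurd}
m^+(H)>\Lambda m\qquad\text{for }1\le H\le\Lambda.
\end{equation}
For $0\le j\le n$, let us say that a real number $H\ge Q$ has \emph{slope $\le j$}
if
$$\varphi(2QH)\le Q^{j+1/2}\varphi(H).$$
We agree that every $H\ge Q$ has slope $\le n+1$.

\begin{Lemme}\label{lemrel}
Suppose that $H$ has slope $\le j$ and that $2QH\le\Lambda$. Let $I$ be a subset
of $\{0,\ldots,n\}$ with $j+1$ elements. Then there exists a non-zero polynomial
$F_I$ in the variables $X_i$ ($i\in I$), of total degree $\le N$ and with
coefficients in $U_H$, such that
$$\ord F_I\ge\frac{m^+(2QH)}{2Q}.$$
\end{Lemme}

\noindent\emph{Proof.} There is nothing to prove if $j=n+1$. Otherwise, the number
of monomials of degree $\le N$ in $j+1$ variables is at least
$$\frac{(N+1)^{j+1}}{(j+1)!}\ge\frac{Q^{j+1}}{(n+1)!\,\lambda^{2n+2}}>Q^{j+1/2}.$$
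So the polynomials of the required shape form a space of dimension
$>\varphi(2QH)$. As $c_2N\le Q\le H$, Lemma \ref{denominator} shows that
$F\mapsto\delta_k^N\sigma_kF$ maps this space to $R_{2QH}$. Hence some $F_I\neq0$
is mapped to zero in $\overline R_{2QH}$. This means that
$v(\delta_k^N\sigma_kF_I)\ge m^+(2QH)$. Now $v(\delta_k^N)\le Q^2$, whereas
$m^+(2QH)>\Lambda\ge2Q^2$ by (\ref{absurd}). Therefore
$$v(\sigma_kF_I)\ge m^+(2QH)/2.$$
Suppose that $\ord F_I<m^+(2QH)/(2Q)$. Then $\ord F_I\le M$, and Lemma \ref{twist}
(i) applies, since $Q\ge N\lambda^2\ge c_1N\log(M+2)$. It gives
$v(\sigma_kF_I)<m^+(2QH)/2$, a contradiction.\CVD

\subsection{Proof of Proposition \ref{gap}.\label{drop}}

\begin{Lemme}\label{lemdrop}
Let $0\le j\le n+1$. Suppose that $H$ has slope $\le j$ and that
$H':=Q'^{\,n+2}H\le\Lambda$. Then
$$\varphi(Q'H'/8)\le Q^{n+3}\,Q'^{\,j-1}\,\varphi(H').$$
\end{Lemme}

\noindent\emph{Proof.} Write $m^+=m^+(H')$. By (\ref{absurd}), and since
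$\Lambda\ge H'\ge Q'^{\,n+2}Q$,
\begin{equation}\label{large}
m^+/Q>Q'^{\,n+2}m.
\end{equation}
As $2QH\le H'$, Lemma \ref{lemrel} provides a polynomial $F_I$ with
$\ord F_I\ge m^+/(2Q)$ for every set $I$ of $j+1$ indices.

\smallskip

(1) We first divide by the $F_I$. Fix a monomial order which refines the total
degree. Let $\cD$ be the set of monomials of degree $\le N'$ which are not
divisible by the leading monomial of any $F_I$. A monomial of $\cD$ has at most
$j$ exponents $\ge N$. Hence
\begin{equation}\label{cardD}
\#\cD\le2^{n+1}N^{n+1}(N'+1)^j.
\end{equation}
Let $\Delta$ be the product of the leading coefficients of the $F_I$ (so
$\Delta=1$ if $j=n+1$). Then $\Delta\in R_{2^{n+1}H}$ and
$v(\Delta)\le2^{n+1}m$. Let $e$ be the number of all monomials of degree $\le N'$.
Since $e\le(N'+1)^{n+1}$, we have
\begin{equation}\label{bounde}
2^{n+1}e\le Q'^{\,n+2}/4.
\end{equation}

Let $G\in\cA(H'/2,N')$. We run through the $e$ monomials in decreasing order. At
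each step we multiply the current polynomial by $\Delta$. Then, if the monomial is
not in $\cD$, we cancel it by subtracting a multiple of an $F_I$ whose leading
monomial divides it; the set $I$ is chosen once and for all for each monomial.
A step increases the index of the space containing the coefficients by at most
$2^{n+1}H$. By (\ref{bounde}), we end with a polynomial $G^*$ supported on $\cD$,
with coefficients in $R_{H'}$. The map $G\mapsto G^*$ is $\FF_q$-linear, and
$\Delta^eG-G^*$ lies in the ideal of $R[X_0,\ldots,X_n]$ generated by the $F_I$.

Let ${\mathcal Z}$ be the subspace of those $G$ for which all the coefficients of
$G^*$ vanish in $\overline R_{H'}$. Its codimension in $\cA(H'/2,N')$ is at most
$\#\cD\,\varphi(H')$. If $G\in{\mathcal Z}$, the coefficients of $G^*$ have
valuation $\ge m^+$, so $\ord(\Delta^eG)\ge m^+/(2Q)$. By (\ref{large}) and
(\ref{bounde}), $v(\Delta^e)\le m^+/(4Q)$, whence $\ord G\ge m^+/(4Q)$. By
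(\ref{large}) again, this exceeds $(c_1c_3k')^2$, so that Lemma \ref{twist} (ii)
applies with $k'$ and $N'$. We obtain
\begin{equation}\label{kernel}
v(\sigma_{k'}G)\ge\frac{Q'm^+}{8Q}\qquad\text{for all }G\in{\mathcal Z}.
\end{equation}

\smallskip

(2) We now exhibit many values of $\sigma_{k'}$ of smaller valuation. Choose
$x\in R_{H'}$ with $v(x)=m^+$. Put $J=\lfloor Q'/(16Q)\rfloor$ and
$$S=\sum_{i=0}^{J-1}x^i\,U_{Q'H'/8}\subset R_{Q'H'/4}.$$
The non-zero elements of the $i$-th summand have valuations in
$[im^+,im^++m]$, and these intervals are disjoint. Thus
$\dim S=J\varphi(Q'H'/8)$, and the non-zero elements of $S$ have valuation
$<Jm^+\le Q'm^+/(16Q)$.

By (\ref{large}), $v(\varepsilon_{k'})\le c_3Q'^{\,2}\le Q'm^+/(16Q)$. So the
non-zero elements of $\varepsilon_{k'}S$ have valuation $<Q'm^+/(8Q)$, and
(\ref{kernel}) shows that
$\varepsilon_{k'}S\cap\sigma_{k'}({\mathcal Z})=\{0\}$. On the other hand,
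$H'/4+c_3Q'\le H'/2$, and Lemma \ref{cartier} gives
$\varepsilon_{k'}S\subset\sigma_{k'}(\cA(H'/2,N'))$. Comparing dimensions, we find
$$J\,\varphi(Q'H'/8)\le\#\cD\,\varphi(H').$$
By (\ref{cardD}), $\#\cD/J=O(Q^{n+2}k'^{\,n+1}Q'^{\,j-1})$. As $k'=O(\log Q)$,
the Lemma follows.\CVD

We can now finish the proof of Proposition \ref{gap}. We construct, by descending
induction on $j=n+1,\ldots,0$, a number $H_j$ of slope $\le j$ such that
$H_j\le Q\,Q'^{(n+3)(n+1-j)}$. By (\ref{room}), Lemma \ref{lemdrop} applies to any
such number.

We start with $H_{n+1}=Q$. Suppose that $H_j$ is constructed, with $j\ge1$, and
put $H'=Q'^{\,n+2}H_j$. We have $(2Q)^{4n+6}\le Q'/8$ and $j\le n+1$. Hence Lemma
\ref{lemdrop} gives
$$\prod_{i=0}^{4n+5}\frac{\varphi((2Q)^{i+1}H')}{\varphi((2Q)^iH')}
\le Q^{n+3+(4n+7)(j-1)}\le Q^{(4n+6)(j-1/2)}.$$
One of the numbers $(2Q)^iH'$ in this product therefore has slope $\le j-1$. We
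take it as $H_{j-1}$.

Finally, we apply Lemma \ref{lemdrop} to $H_0$. With $H'=Q'^{\,n+2}H_0$, we get
$$\varphi(Q'H'/8)\le Q^{n+3}Q'^{-1}\varphi(H')<\varphi(H').$$
This is impossible, because $\varphi$ is non-decreasing. So (\ref{absurd}) is
false, and $m^+(\Lambda)\le\Lambda m$.\CVD

\subsection{End of the proof of Theorem \ref{theo3}.\label{end}}

We may discard those $\alpha_i$ which are zero. If $|\alpha_i|>1$, we replace
$\alpha_i$ by its inverse. This multiplies $W$ by $\alpha_i^{1-d_i}$, which has
absolute value $\le1$. Next, replacing every $\alpha_i$ by $\alpha_i^{q^b}$ changes
$W$ into $W^{q^b}$, which has the same dimension. By Lemmata \ref{formal} and
\ref{strict}, we may thus suppose that the $\alpha_i$ have absolute value $\le1$ and
lie in a strictly admissible field $L$. The extension of constants made at the
beginning of this Section replaces $W$ by its span over the larger finite field,
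whose dimension over that field is at most $\cN$.

We take $\xi_i=\alpha_i$ for $i\le l$, we complete these elements to a system of
generators $\xi_1,\ldots,\xi_r$ as above, and we put $d_i=1$ for $i>l$. Then
$W\subset R_1$, and $R_H$ is contained in a sum of at most $(H+1)^r$ multiples of
$W$. Hence
\begin{equation}\label{count}
\#V_H\le(H+1)^r\cN.
\end{equation}

Let $x\in W$ be non-zero, and put $M=v(x)$. We may suppose that $M$ is large. Let
$\Lambda$ be as in Proposition \ref{gap}. If $\Lambda\le w\le M$, this Proposition,
with $m=w/\Lambda$, gives an element of $V_\Lambda$ in $(w/\Lambda,w]$. Subtracting
it from $w$ leaves a number in $[0,(1-1/\Lambda)w)$. Starting from any
$w\in[0,M]$, we reach in this way a number $<\Lambda$ in at most
$\Lambda\log M\le\Lambda^2$ steps. The sum of the subtracted elements belongs to
$V_{\Lambda^3}$.

So the intervals $[w',w'+\Lambda)$, for $w'\in V_{\Lambda^3}$, cover $[0,M]$. By
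(\ref{count}),
$$M\le\Lambda(\Lambda^3+1)^r\cN\le(\log M)^{c_4}\cN.$$
For $M$ large this implies $M\le\cN^2$, and then $M\le\cN(2\log\cN)^{c_4}$. Theorem
\ref{theo3} is proved, and with it Theorem \ref{theo1}.\CVD

\section{Proofs of Corollaries \ref{coro1} and \ref{coro2}.\label{appli}}

\noindent\emph{Proof of Corollary \ref{coro1}.} We may suppose that
$\alpha_1,\ldots,\alpha_\kappa$ is a transcendence basis of $K(\alpha)$ over $K$.
Put $A'=A[\alpha_1,\ldots,\alpha_\kappa]$.

(i) Let $W$ be the space spanned by the numbers $T^{\nu_0}\alpha^\nu$ with
$\nu_0\le H$ and all $\nu_i\le D$. Choose a basis of $K(\alpha)$ over the fraction
field of $A'$ which contains $1$. Let $\delta\in A'$ be a common denominator for
the matrices of multiplication by the $\alpha_i$. The coordinates of an element of
$\delta^{lD}W$ lie in $A'$. They have degree $\le H+O(D)$ in $T$ and degree $O(D)$
in $\alpha_1,\ldots,\alpha_\kappa$. So $\dim W=O((H+D)D^\kappa)$, and Theorem
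\ref{theo3} applies.

(ii) Put $a=\lceil(2D)^{1/\kappa}\rceil$ and $b=\kappa aH$. The polynomials
$P\in A[X_1,\ldots,X_\kappa]$ with $\deg_TP\le b$ and $\deg_{X_i}P<a$ form an
$\FF_q$-vector space of dimension $\ge2D(b+1)$. Their values at
$(\beta_1,\ldots,\beta_\kappa)$ lie in the Riemann--Roch space of an effective
divisor of $K(\beta)$, whose degree over $\FF_q$ is at most $D(b+\kappa aH)=2Db$.
This space has dimension $\le2Db+D$ over $\FF_q$. So some $P\neq0$ vanishes at
$(\beta_1,\ldots,\beta_\kappa)$. We may suppose that
$\max_i|\alpha_i-\beta_i|\le1$, and then
$$\log|P(\alpha_1,\ldots,\alpha_\kappa)|\le\log\max_i|\alpha_i-\beta_i|+O(b).$$
The value on the left is not zero. We conclude by Theorem \ref{theo3}, with
$\cN=(b+1)a^\kappa=O(HD^{1+1/\kappa})$.\CVD

For Corollary \ref{coro2} we need one more Lemma.

\begin{Lemme}\label{functions}
The functions $z,t,E,g,h$ on $\Omega$ are algebraically independent over $C$.
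\end{Lemme}

\noindent\emph{Proof.} The functions $E,g,h$ are algebraically independent by
\cite[Theorem 1]{BP}. They are $A$-periodic, so $z$ is transcendental over
$C(E,g,h)$. The field $C(z,E,g,h)$ is stable under the action of $\GL_2(A)$. If $t$
were algebraic over it, the same would be true of all the functions
$f_a(z)=\eC(\opi/(z-a))$, $a\in A$. It is therefore enough to show that the $f_a$
are algebraically independent over $C$.

Take a relation which involves as few of them as possible, and which has minimal
degree in one of them, say $f_a$. Each $f_{a'}$ is holomorphic on
$C\setminus\{a'\}$, and the relation extends by analytic continuation. Its term of
degree $0$ in $f_a$ is a non-zero function, holomorphic near $a$. This function
vanishes at the zeros $a+1/b$ of $f_a$, for all $b\in A$ of large degree. This is
impossible, as these points tend to $a$.\CVD

\noindent\emph{Proof of Corollary \ref{coro2}.} Suppose that a non-zero polynomial
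$P$ with coefficients in $\EE$ vanishes at the five numbers. By Lemma
\ref{functions}, $P(z,t,E,g,h)$ is a non-zero holomorphic function on the connected
space $\Omega$, so its zeros are isolated. Since $\opi\in\EE$ and
$t\cdot\exp(1;\opi z)=1$, the five numbers are coordinates of an isolated solution
of an elementary system over $\EE$. They belong to $\EE$ by Theorem \ref{theo2}
(i). The last assertion is Corollary \ref{coro1} (i), with $\kappa\le3$.\CVD

\noindent\textbf{Remark.} The inequality also shows that certain explicit numbers
are not isolated. Let $\zeta=\sum_{i\ge1}T^{-n_i}$ with $n_i=2^{i^2}$. The ratio
$n_{i+1}/n_i$ grows faster than any power of $\log n_i$, so the partial sums of
this series violate Corollary \ref{coro1} (i). Hence $\zeta\notin\EE$, and $\zeta$
is transcendental over the field generated by all isolated numbers and all the
periods in Theorem \ref{theo2} (ii). By Corollary \ref{coro2}, if one of
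$z,t(z),E(z),g(z),h(z)$ belongs to $\zeta+\overline K$, these five numbers are
algebraically independent over that field.

\end{document}
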